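\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dC}{\mathbb C}
\newcommand{\dR}{\mathbb R}
\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\IND}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large deviations for the complex spectrum of heavy-tailed matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

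\begin{abstract}
We study the complex eigenvalues of an $n\times n$ matrix whose entries are iid, heavy-tailed and have a bounded density. When the tails are regularly varying with index $-\alpha$, $0<\alpha<2$, we prove a large deviation principle with speed $n$ for the empirical spectral distribution. The rate function depends only on $\alpha$, and the closure of its domain is the set of rotation invariant measures. When the tails are stretched exponential, we prove a large deviation principle with speed $n^{1+\alpha/2}$. Both results rest on the validity of Girko's Hermitization at these exponential scales, which we establish by bounding small singular values at many shifts simultaneously.
\end{abstract}

\section{Introduction}

\subsection{Large deviations for the eigenvalues of non-Hermitian matrices}

\paragraph{Background}
The \emph{empirical spectral distribution} (ESD) of $Y\in M_n(\dC)$ is the measure
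$$L_Y=\frac1n\sum_{k=1}^n\delta_{\lambda_k(Y)}\in\cP(\dC).$$
We fix smooth compactly supported functions $f_k$, bounded by $1$, whose span is dense in $C_0(\dC)$, and we set $d(\mu,\nu)=\sum_{k\ge1}2^{-k}|\int f_k\,d(\mu-\nu)|$. This distance induces the weak topology on $\cP(\dC)$. Random variables $Z_n$ satisfy a \emph{large deviation principle} (LDP) with speed $v_n$ and good rate function $J$ if $J$ has compact level sets and, for all closed $F$ and open $O$,
$$\limsup_n \frac1{v_n}\ln\dP(Z_n\in F)\le-\inf_FJ,\qquad \liminf_n\frac1{v_n}\ln\dP(Z_n\in O)\ge-\inf_OJ .$$

For Hermitian matrices with independent entries, the speed of the LDP for the ESD depends on the tails. It is $n^2$ for Gaussian entries \cite{BAG}, $n^{1+\alpha/2}$ for stretched exponential tails \cite{BC}, and $n^2p$ for sparse matrices of density $(\ln n)/n\ll p\ll1$ \cite{Aug}. Bordenave, Guionnet and Male \cite{BGM} obtained the speed $n$ for L\'evy matrices and for matrices with bounded average degree. They view the matrix as a weighted graph, prove an LDP for its neighborhood distribution, and use the continuity of the ESD as a function of that distribution.

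Without symmetry, the typical behavior of the ESD is known for iid entries with finite variance \cite{Gir,Bai,TV}, with heavy tails \cite{BCC}, and in the sparse regime \cite{SSS}. LDPs are known for the Ginibre ensembles \cite{BAZ,PH}, where the joint density of the eigenvalues is explicit. Deviations of the spectral radius were recently studied by Han \cite{Han}. To our knowledge, no LDP has been proved for the ESD of a matrix with non-Gaussian iid entries. The Hermitian arguments do not apply, because the complex spectrum is not a continuous function of the neighborhood distribution. A long directed cycle and a long directed path have the same local limit, but the first has its eigenvalues on the unit circle and the second is nilpotent.

We prove LDPs for the complex spectrum in the two heavy-tailed regimes of \cite{BGM} and \cite{BC}.

\paragraph{L\'evy matrices}
Let $X$ be a random variable with a bounded density on $\dR$ or on $\dC$. Assume that $F(t)=\dP(|X|\ge t)$ is regularly varying at infinity with index $-\alpha$, where $0<\alpha<2$. Choose $a_n$ with $nF(a_n)=1$, take iid copies $X_{ij}$ of $X$, and set
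\begin{equation}\label{eq:levy}
Y=(X_{ij}/a_n)_{1\le i,j\le n}.
\end{equation}

\begin{theorem}\label{thA}
For the matrix \eqref{eq:levy}, $L_Y$ satisfies an LDP in $\cP(\dC)$ with speed $n$ and a good rate function $J_\alpha$. This function depends only on $\alpha$ and has a unique minimizer.
\end{theorem}

The minimizer is the almost sure limit of $L_Y$, so it is the law found by Bordenave, Caputo and Chafa\"i \cite{BCC}. There is no assumption on the argument of $X$; for instance $X$ may be positive. The next statement identifies the deviations which occur at this speed.

\begin{theorem}\label{thB}
The closure of $\{\mu: J_\alpha(\mu)<\infty\}$ is the set of rotation invariant probability measures on $\dC$.
\end{theorem}

\paragraph{The rate function}
The moduli of the entries of $Y$ define a directed weighted network. The large deviations of its neighborhood distribution $\rho$ are governed by the entropy $\Sigma_\alpha(\rho)$ of \cite{BGM}. To each $\rho$ of finite entropy we attach, in Section \ref{sec:prelim}, its Brown measure $L_\rho\in\cP(\dC)$. The rate function is
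\begin{equation}\label{eq:J}
J_\alpha(\mu)=\inf\{\Sigma_\alpha(\rho):L_\rho=\mu\}.
\end{equation}
Thus the contraction formula of the Hermitian case survives, although the spectrum is not a continuous function of the network.

\paragraph{Stretched exponential tails}
Now let $\dE X=0$ and $\dE|X|^2=1$. Assume that, conditionally on $\Im X$, the variable $\Re X$ has a density bounded by a constant. Assume also that, for some $0<\alpha<2$, $X/t$ satisfies an LDP in $\dC$ as $t\to\infty$, with speed $t^\alpha$ and a good rate function $I$ such that $I(x)\ge c|x|^\alpha$ for some $c>0$. Densities proportional to $e^{-a|x|^\alpha}$ on $\dR$ or $\dC$ are examples. Set
\begin{equation}\label{eq:stretched}
Y=(X_{ij}/\sqrt n)_{1\le i,j\le n}.
\end{equation}
For $A\in M_m(\dC)$, put $\cI(A)=\frac1m\sum_{i,j}I(A_{ij})$. Let $L^\boxplus_A$ be the Brown measure of the sum of $A$ and a free circular element; its definition is recalled in Section \ref{sec:stretched}.

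\begin{theorem}\label{thC}
For the matrix \eqref{eq:stretched}, $L_Y$ satisfies an LDP in $\cP(\dC)$ with speed $n^{1+\alpha/2}$ and good rate function
$$J_I(\mu)=\lim_{\delta\downarrow0}\ \inf\big\{\cI(A):m\ge1,\ A\in M_m(\dC),\ d(L_A^\boxplus,\mu)\le\delta\big\}.$$
Its unique minimizer is the circular law.
\end{theorem}

\subsection{Hermitization at the exponential scale}

Singular values are listed in increasing order, $s_1\le\dots\le s_n$. For $A\in M_n(\dC)$ and $\eta\ge0$, set
$$\ell_{A,\eta}(z)=\frac1{2n}\sum_{j=1}^n\ln\big(s_j(A-z)^2+\eta^2\big),\qquad L_{A,\eta}=\frac1{2\pi}\Delta\ell_{A,\eta}.$$
Girko's Hermitization \cite{Gir} starts from the identity $L_A=L_{A,0}$. For $\eta>0$, the measure $L_{A,\eta}$ is as stable under perturbations as a Hermitian ESD. The difficulty is to remove $\eta$ outside an event which is negligible at the scale of the LDP.

Let $Y=Y_n$ have independent entries, not necessarily identically distributed, and put
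$$q(t)=\max_{i,j}\ \sup_{y\in\dC}\ \dP(|Y_{ij}-y|\le t).$$
We consider two sets of conditions. Each is required for all large $n$ and all $i,j$, with constants $C_0\ge1$ and $\beta,t_0\in(0,1]$.
\begin{itemize}
\item[(S)] For all $t>0$, $q(t)\le n^{C_0}t$ and $\dP(|Y_{ij}|\ge t)\le n^{C_0}t^{-\beta}$. For all $t\le t_0$,
$$q(t)\le1-C_0^{-1}\min(1,t^{-\beta}/n).$$
\item[(S$'$)] Conditionally on $\Im Y_{ij}$, the variable $\Re Y_{ij}$ has a density bounded by $C_0\sqrt n$. Moreover, $\dP(|Y_{ij}|\ge n^{C_0})\le e^{-n^2}$.
\end{itemize}

\begin{theorem}\label{thD}
Assume either that \emph{(S)} holds and $v_n=n$, or that \emph{(S$'$)} holds and $n\le v_n\le n^2/\ln^5n$. Then, for every $\delta>0$,
$$\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \frac1{v_n}\ln\dP\big(d(L_Y,L_{Y,\eta})>\delta\big)=-\infty .$$
\end{theorem}

An estimate at a single point $z$ cannot give this result. The determinant of $Y-z$ is affine in each entry, so tuning one entry typically divides it by $e^{\delta n}$ at a cost of only $e^{-O(n)}$. However, a change in the ESD requires a small determinant on a set of positive area. We show that $K$ distinct points impose $K$ independent constraints, and we let $K$ be large. For L\'evy matrices this must be done without a bound on $\|Y\|$, since entries of size $e^{cn}$ also cost only $e^{-O(n)}$.

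The control of singular values by distances between rows and subspaces goes back to \cite{TV} and was adapted to heavy tails in \cite{BCC}. Products of singular values are followed under the addition of rows in \cite{SSS}, and column selection is used to bound intermediate singular values in \cite{Ngu}. Joint estimates at two shifts were used to bound eigenvalue gaps in \cite{Ge,BGKS}.

Two cases remain open. We do not treat entries with atoms, and we do not treat matrices with bounded average degree. In the latter case the conclusion of Theorem \ref{thD} is false. Indeed, a directed Erd\H{o}s--R\'enyi graph with edge probability $c/n$ is a Hamiltonian path with probability $e^{-O(n)}$. On that event $L_Y=\delta_0$, while $L_{Y,\eta}$ is close to the uniform law on the unit circle.

\subsection{Organization of the paper}

Section \ref{sec:prelim} gathers facts on $L_{A,\eta}$ and defines the terms in \eqref{eq:J}. Theorem \ref{thD} is proved in Section \ref{sec:small}, Theorems \ref{thA} and \ref{thB} in Section \ref{sec:levy}, and Theorem \ref{thC} in Section \ref{sec:stretched}. We write $D_R=\{|z|\le R\}$ and $\|A\|_\HS^2=\tr A^*A$. The constants $c,C>0$ do not depend on $n$ and may change from line to line.

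\section{Regularized spectral measures and networks}\label{sec:prelim}

\subsection{Regularization}

By the Cauchy--Binet formula, $\det((A-z)^*(A-z)+\eta^2)$ is a sum of squared moduli of polynomials in $z$. Hence $\ell_{A,\eta}$ is subharmonic. Since $\ell_{A,\eta}(z)-\ln|z|\to0$ at infinity, $L_{A,\eta}$ is a probability measure and $\ell_{A,\eta}$ is its logarithmic potential.

We call an $n\times n$ matrix \emph{$\kappa$-negligible} if it is the sum of a matrix of rank at most $\kappa n$ and a matrix $E$ with $\|E\|_\HS^2\le\kappa n$.

\begin{lemma}\label{le:reg}
Let $\delta>0$. The constants below do not depend on $n$.
\begin{enumerate}
\item[(i)] For each $\eta>0$ there is $\kappa>0$ such that $d(L_{A,\eta},L_{B,\eta})\le\delta$ whenever $A-B$ is $\kappa$-negligible.
\item[(ii)] There are $R,\kappa>0$ such that, for all $A$ and $\eta$, $d(L_A,L_{A,\eta})\le\delta$ whenever
$$\area\{z\in D_R:\ell_{A,\eta}(z)-\ell_{A,0}(z)>\kappa\}\le\kappa .$$
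\item[(iii)] We have $\int\ln(1+|z|^2)\,dL_A\le\frac1n\sum_i\ln\big(1+\sum_j|A_{ij}|^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $\int f_k\,dL_{A,\eta}=-\frac1{2\pi}\int\nabla f_k\cdot\nabla\ell_{A,\eta}$. The quantity $-2n\,\partial_z\ell_{A,\eta}$ is the trace of an off-diagonal block of the resolvent, at $i\eta$, of the Hermitian matrix
\begin{equation}\label{eq:herm}
\begin{pmatrix}0&A-z\\(A-z)^*&0\end{pmatrix}.
\end{equation}
By the resolvent identity, $|\nabla\ell_{A,\eta}-\nabla\ell_{B,\eta}|\le C(\kappa/\eta+\sqrt\kappa/\eta^2)$.

For (ii), the function $g=\ell_{A,\eta}-\ell_{A,0}\ge0$ is a difference of potentials of probability measures. Thus $\|\nabla g\|_{L^{3/2}(D_R)}\le C_R$. The function $(g-\kappa)_+$ vanishes on half of $D_R$, so the Poincar\'e inequality bounds its $L^{3/2}(D_R)$ norm by a constant depending on $R$. H\"older's inequality then gives $\int_{D_R}g\le\pi R^2\kappa+C_R\kappa^{1/3}$. Finally, $\int f_k\,d(L_{A,\eta}-L_A)=\frac1{2\pi}\int g\,\Delta f_k$.

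For (iii), Weyl's inequalities bound the left side by $\frac1n\ln\det(1+AA^*)$, and we apply Hadamard's inequality.
\end{proof}

The set $\cM$ of positive measures on $\dC$ of mass at most $1$ is compact for $d$. We will prove the LDPs in $\cM$ and check that
\begin{equation}\label{eq:tight}
\lim_{b\to\infty}\limsup_n\frac1{v_n}\ln\dP\Big(\int\ln(1+|z|^2)\,dL_Y>b\Big)=-\infty .
\end{equation}
The probability measures for which this integral is at most $b$ form a compact set. So \eqref{eq:tight} forces the rate function to be infinite outside $\cP(\dC)$, and the LDP holds in $\cP(\dC)$ with a good rate function \cite[Lemma 4.1.5]{DZ}.

\subsection{Entropy of directed networks}

A non-negative matrix $A$ with zero diagonal is a network on $\{1,\dots,n\}$ in the sense of \cite[Section 4]{BGM}. The pair $\{u,v\}$ is an edge if its mark $(A_{uv},A_{vu})\in\dR^2$ is non-zero. Let $U(A)$ be the law of this network rooted at a uniform vertex. Rooted networks carry the local topology, in which one compares, for small $\eps$, the bounded neighborhoods of the root formed by the marks of norm at least $\eps$. Their laws carry the weak topology.

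Let $\lambda_\alpha(dt)=\alpha t^{-\alpha-1}dt$ on $(0,\infty)$ and $\Lambda=\lambda_\alpha\otimes\delta_0+\delta_0\otimes\lambda_\alpha$.

\begin{theorem}[{\cite[Theorem 4.1 and Lemma 4.2]{BGM}}]\label{th:BGM}
Suppose that the pairs $(A_{uv},A_{vu})$, $u<v$, are iid with a law $\gamma_n$ invariant under exchange of the coordinates. Suppose that $n\gamma_n(B)\to\Lambda(B)$ for every Borel set $B\not\ni0$. Then $U(A)$ satisfies an LDP with speed $n$ and a good rate function $\Sigma_\alpha$. It vanishes only at the law of the Poisson weighted infinite tree with intensity $\Lambda$.
\end{theorem}

We restrict this LDP to the closure of the set of all measures $U(A)$.

\subsection{Brown measure of a network}

Let $\varphi$ be equal to $0$ on $[0,1]$, equal to $1$ on $[2,\infty)$, and linear in between. For $\eps,M>0$ and a matrix $A$ with zero diagonal, set
$$W(u)=\sum_v\Big(|A_{uv}|\,\varphi(2|A_{uv}|/\eps)+|A_{vu}|\,\varphi(2|A_{vu}|/\eps)\Big),$$
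$$A^{\eps,M}_{uv}=A_{uv}\,\varphi(|A_{uv}|/\eps)\,\big(1-\varphi(W(u)/M)\big)\big(1-\varphi(W(v)/M)\big).$$
The matrix $A^{\eps,M}$ has norm at most $2M$, and its graph has degrees at most $2M/\eps$.

The normalized trace of a polynomial in $A^{\eps,M}$ and its adjoint is the integral of a bounded continuous function against $U(A)$. For $\eta>0$, the function $\ln(x+\eta^2)$ is a uniform limit of polynomials on compact subsets of $[0,\infty)$. Therefore $U(A)\mapsto L_{A^{\eps,M},\eta}$ extends to a continuous map
$$\rho\mapsto\Phi_{\eta,\eps,M}(\rho)\in\cM .$$
This is the regularized Brown measure of the truncated operator of the network.

\begin{proposition}\label{prop:brown}
For every $\rho$ with $\Sigma_\alpha(\rho)<\infty$ there is $L_\rho\in\cP(\dC)$ such that, for all $T$,
$$\limsup_{\eta\to0}\ \limsup_{\eps\to0}\ \limsup_{M\to\infty}\ \sup_{\Sigma_\alpha(\rho)\le T}d\big(\Phi_{\eta,\eps,M}(\rho),L_\rho\big)=0 .$$
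\end{proposition}

We call $L_\rho$ the Brown measure of $\rho$. The proposition is proved together with Theorem \ref{thA}.

\section{Small singular values}\label{sec:small}

Throughout this section $Y$ satisfies (S) or (S$'$). Under (S$'$) we put $t_0=1$. The entries have no atoms, so for each fixed $z$ all square submatrices of $Y-z$ are almost surely invertible.

\subsection{Small ball probabilities}

\begin{lemma}\label{le:ball}
Let $x$ be a row or a column of $Y$, possibly with some coordinates deleted. Let $B$ be a deterministic matrix with at least $j\ge1$ singular values $\ge s$, and let $b$ be a vector. For all $t>0$,
\begin{equation}\label{eq:ball}
\dP\Big(\|Bx-b\|\le\frac{st}2\sqrt{j/n}\Big)\le q(t)^{j/4}.
\end{equation}
Under \emph{(S$'$)}, we also have $\dP(\|Bx-b\|\le st)\le(Ctn/j)^{j/2}$.
\end{lemma}

\begin{proof}
We may assume that $s=1$ and that $B=\Pi$ is an orthogonal projection of rank $j$. We select columns by volume sampling, as in \cite{AB}. Write $\Pi_S$ for the principal submatrix indexed by $S$, and let $r=\lceil j/2\rceil$. Then
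$$\sum_{|S|=r}\det\Pi_S=\binom jr,\qquad\sum_{|S|=r}\sum_{i\in S}\det\Pi_{S\setminus i}\le n\binom j{r-1}\le n\binom jr .$$
So there is a set $S$ of size $r$ with $\Pi_S$ invertible and $\tr\Pi_S^{-1}\le n$. Condition on the coordinates of $x$ outside $S$. By least squares, there is a vector $y$ such that, for every $i\in S$,
$$\|\Pi x-b\|^2\ge(x_S-y)^*\Pi_S(x_S-y)\ge|x_i-y_i|^2/(\Pi_S^{-1})_{ii}.$$
At least $r/2\ge j/4$ indices satisfy $(\Pi_S^{-1})_{ii}\le4n/j$. The event in \eqref{eq:ball} forces $|x_i-y_i|\le t$ for all of them, which proves \eqref{eq:ball}.

Under (S$'$), condition also on $\Im x$. The event confines $\Re x_S$ to an ellipsoid of volume at most $(Ct/\sqrt r)^r(\det\Re\Pi_S)^{-1/2}$. Concavity of $\ln\det$ and the arithmetic-geometric mean inequality give $\det\Re\Pi_S\ge\det\Pi_S\ge(r/n)^r$. It remains to multiply by the density bound $(C_0\sqrt n)^r$.
\end{proof}

\subsection{Intermediate singular values}

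\begin{proposition}\label{prop:inter}
Let $\lambda\ge1$ and $k=\lceil8\lambda\rceil$. For all $z\in\dC$ and $k<m\le n$,
$$\dE\prod_{k<j\le m}s_j(Y-z)^{-\lambda}\le\Big(\frac{Cn}{t_0m}\Big)^{C_1\lambda m}.$$
Here $C_1$ depends only on $C_0$ and $\beta$. The constant $C\ge e$ depends only on $C_0,\beta,\lambda$ under \emph{(S)}, and only on $C_0$ under \emph{(S$'$)}.
\end{proposition}

\begin{proof}
Let $h$ be the distance from a row of $Y-z$ to a fixed subspace of codimension $j\ge8\lambda$. We first show that
\begin{equation}\label{eq:dist}
\dE h^{-\lambda}\le\Big(\frac{Cn}{t_0j}\Big)^{C_1\lambda}.
\end{equation}
Under (S$'$) this follows by integrating the second bound of Lemma \ref{le:ball}. Under (S), put $\tau=2h\sqrt{n/j}$. Then $\dP(\tau\le t)\le q(t)^{j/4}\le(n^{C_0}t)^{2\lambda}$. If $j\le\sqrt n$, this gives
$$\dE\tau^{-\lambda}\le2n^{C_0\lambda}\le2(n/j)^{2C_0\lambda}.$$
If $j>\sqrt n$, we split the integral $\dE\tau^{-\lambda}=\int_0^\infty\lambda t^{-\lambda-1}\dP(\tau\le t)\,dt$ into three ranges.
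\begin{itemize}
\item The range $t\ge t_0$ contributes at most $t_0^{-\lambda}$.
\item For $n^{-1/\beta}\le t\le t_0$, we have $\dP(\tau\le t)\le\exp(-cjt^{-\beta}/n)$. This range contributes at most $C(n/j)^{\lambda/\beta}$.
\item For the remaining $t$, we have $\dP(\tau\le t)\le\min\big(e^{-c\sqrt n},(n^{C_0}t)^{2\lambda}\big)\le e^{-c\sqrt n/4}(n^{C_0}t)^{3\lambda/2}$. This range contributes at most $C$.
\end{itemize}
This proves \eqref{eq:dist}.

For a set $S$ of rows of $Y-z$, let $\vol(S)$ be the square root of their Gram determinant. If $|S|=n-m$, let $S^+$ be obtained by adding to $S$ the first $m-k$ rows outside it. Interlacing and the Cauchy--Binet formula give
$$\vol(S^+)\le\prod_{j>k}s_j,\qquad\prod_{j>m}s_j^2\le\sum_{|S|=n-m}\vol(S)^2 .$$
Taking $S$ of maximal volume, we deduce that
$$\prod_{k<j\le m}s_j^{-\lambda}\le\binom nm^{\lambda/2}\sum_{|S|=n-m}\Big(\frac{\vol(S)}{\vol(S^+)}\Big)^\lambda .$$
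For fixed $S$, the ratio $\vol(S^+)/\vol(S)$ is the product of the distances from each added row to the span of the preceding rows. These spans have codimensions $m,m-1,\dots,k+1$. We apply \eqref{eq:dist} successively, and use that $\binom nm$ and $\prod_{j\le m}(n/j)$ are at most $(en/m)^m$.
\end{proof}

\subsection{Many shifts without a bound on the norm}

We say that points of $\dC$ are \emph{separated} if their mutual distances are at least $n^{-2}$. Put $G(z)=(Y-z)^{-1}$.

\begin{proposition}\label{prop:K}
Assume \emph{(S)} and fix $K\ge1$ and $\delta,R>0$. For $n$ large, for all $i,j$ and all separated points $z_1,\dots,z_K\in D_R$,
$$\dP\big(|G_{ij}(z_l)|\ge e^{\delta n}\text{ for all }l\le K\big)\le e^{-K\delta n/5}.$$
\end{proposition}

\begin{proof}
Let $x$ be row $j$ of $Y$ and $y$ be column $i$ of $Y$, both without the entry $Y_{ji}$. Let $H_l$ be the inverse of the matrix obtained from $Y-z_l$ by deleting row $j$ and column $i$. The objects $x$, $y$, $Y_{ji}$ and $(H_l)_l$ are independent. The Schur complement formula reads
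\begin{equation}\label{eq:schur}
\frac1{G_{ij}(z_l)}=(Y-z_l)_{ji}-(x-z_le)^{\mathsf T}u_l,\qquad u_l=H_l(y-z_le').
\end{equation}
Here $e$ and $e'$ are fixed coordinate vectors, or zero if $i=j$. We claim that, with probability at least $1-e^{-cn^{5/4}}$,
\begin{equation}\label{eq:indep}
\Big\|\sum_lw_lu_l\Big\|\ge e^{-n^{3/4}}\quad\text{for all unit vectors }w\in\dC^K .
\end{equation}
On this event, the matrix with rows $u_l^{\mathsf T}$ has $K$ singular values at least $e^{-n^{3/4}}$. We apply \eqref{eq:ball} to $x$, conditionally on everything else. The $K$ numbers in \eqref{eq:schur} are then all at most $e^{-\delta n}$ in modulus with probability at most $\big(n^Ce^{n^{3/4}-\delta n}\big)^{K/4}$. This gives the proposition. We now prove the claim in three steps.

\emph{Step 1: a rational function of a principal submatrix.} Fix a unit vector $w$. Let $Y'$ be the principal submatrix of $Y$ without the indices $i$ and $j$. Write
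$$r(\zeta)=\sum_l\frac{w_l}{\zeta-z_l}=\frac{p(\zeta)}{\prod_l(\zeta-z_l)},\qquad p(\zeta)=a\prod_m\frac{\zeta-\zeta_m}{1+|\zeta_m|},$$
where the last product runs over the at most $K-1$ roots of $p$. By separation, $\max_l|p(z_l)|\ge K^{-1/2}n^{-2K}$. Since $|p(z_l)|\le|a|(1+R)^K$, we get $|a|\ge n^{-3K}$.

Up to the factor $a$, the matrix $r(Y')$ is a product of at most $2K$ matrices of the form $(Y'-z_l)^{-1}$ or $(Y'-\zeta_m)/(1+|\zeta_m|)$. Let $\kappa=1/(8K)$. We check that, with probability at least $1-e^{-cn^{3/2}}$, each of them has at most $\kappa n$ singular values below $e^{-2\sqrt n}$.

The probability that $\kappa n$ entries of $Y$ exceed $e^{\sqrt n}$ in modulus is at most $(n^{C_0+2}e^{-\beta\sqrt n})^{\kappa n}$. Outside this event, $Y'$ is the sum of a matrix of norm at most $ne^{\sqrt n}$ and a matrix of rank at most $\kappa n$. This settles the factors $(Y'-z_l)^{-1}$ and the factors with $|\zeta_m|\ge2ne^{\sqrt n}$. For the other roots, $(1+|\zeta_m|)e^{-2\sqrt n}\le e^{-\sqrt n/2}$. Proposition \ref{prop:inter}, applied to $Y'$ with $\lambda=1$, gives
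$$\dP\big(s_{\lceil\kappa n\rceil}(Y'-\zeta_m)\le e^{-\sqrt n/2}\big)\le e^{Cn-(\kappa n-8)\sqrt n/2}.$$
This settles the remaining factors. Now $s_{b+b'+1}(AB)\ge s_{b+1}(A)s_{b'+1}(B)$ for any square matrices. So $r(Y')$ has at most $n/4$ singular values below $e^{-5K\sqrt n}$.

\emph{Step 2: a fixed linear combination.} By the Schur complement formula, a submatrix of $H_l$ differs from $(Y'-z_l)^{-1}$ by rank at most one. Its position does not depend on $l$. So a submatrix of $\Gamma=\sum_lw_lH_l$ differs from $r(Y')$ by rank at most $K$. By Step 1, with probability at least $1-e^{-cn^{3/2}}$, the matrix $\Gamma$ has at least $n/2$ singular values $\ge e^{-5K\sqrt n}$.

We have $\sum_lw_lu_l=\Gamma y-b$, where $(\Gamma,b)$ is independent of $y$. Applying \eqref{eq:ball} to $y$ gives
$$\dP\Big(\Big\|\sum_lw_lu_l\Big\|\le2e^{-n^{3/4}}\Big)\le e^{-cn^{3/2}}+\big(n^Ce^{5K\sqrt n-n^{3/4}}\big)^{n/8}\le2e^{-cn^{3/2}} .$$

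\emph{Step 3: a net.} The norm of $H_l$ is at most $\sqrt n$ divided by the least distance from a row of $H_l^{-1}$ to the span of the other rows. We use \eqref{eq:ball} with $j=1$ for these distances, and the tail bound in (S) for $y$. With probability at least $1-e^{-cn^{5/4}}$, we get $\|u_l\|\le e^{2n^{5/4}}$ for all $l$. The unit sphere of $\dC^K$ has a net of mesh $e^{-3n^{5/4}}$ with at most $e^{7Kn^{5/4}}$ points. Step 2 and a union bound over this net yield \eqref{eq:indep}.
\end{proof}

\subsection{Many shifts with multiplicity}

At speeds much larger than $n$, the number of singular values left out by Proposition \ref{prop:inter} grows with $n$. The next estimate gains $k^2$ constraints per point.

\begin{proposition}\label{prop:Kk}
Assume \emph{(S$'$)} and fix $R$. There is $C$ such that, for $n$ large, for all $1\le k,K<n$, all $s>0$ and all separated points $z_1,\dots,z_K\in D_R$,
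$$\dP\big(\|Y\|\le n^{C_0+1}\text{ and }s_k(Y-z_l)\le s\text{ for all }l\le K\big)\le(n^{CK}s)^{Kk^2}.$$
\end{proposition}

\begin{proof}
We may assume that $s\le n^{-CK}$ with $C$ large. We first work on the event in the statement. For each $l$, choose a submatrix $A_l$ of $Y-z_l$ of size $n-k$ whose determinant has maximal modulus. After permuting rows and columns, write
$$Y-z_l=\begin{pmatrix}A_l&B_l\\B_l'&A_l'\end{pmatrix},\qquad Z_l=A_l'-B_l'A_l^{-1}B_l,$$
$$V_l=\begin{pmatrix}-A_l^{-1}B_l\\1\end{pmatrix},\qquad V_l'=\begin{pmatrix}-B_l'A_l^{-1}&1\end{pmatrix}.$$
By Cramer's rule and maximality, the entries of $V_l$ have modulus at most $1$.

The entries of $Z_l$ have modulus at most $ns$, by the following argument from \cite{GT}. Border $A_l$ with the row and the column of a non-zero entry $\zeta$ of $Z_l$. By maximality, the largest entry of the inverse of the bordered matrix has modulus $1/|\zeta|$. Its least singular value is therefore at least $|\zeta|/n$. By interlacing, this value is at most $s_k(Y-z_l)$. In particular, $\|(Y-z_l)V_l\|=\|Z_l\|\le n^2s$.

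Next we show that $V=(V_1\ \cdots\ V_K)$ is well conditioned. Let $w=(w_1,\dots,w_K)\in(\dC^k)^K$ be a unit vector, and choose $l$ with $\|w_l\|\ge K^{-1/2}$. Let $p(\zeta)=\prod_{m\ne l}(\zeta-z_m)$. For every $m$ we have $\|p(Y)V_m-p(z_m)V_m\|\le n^{C'K}s$, where $C'$ depends only on $C_0$. Applying $p(Y)$ to $Vw$, we find
$$n^{-2K}K^{-1/2}\le\|p(z_l)V_lw_l\|\le n^{C'K}(\|Vw\|+Ks).$$
Hence $\|Vw\|\ge\sigma$ with $\sigma=n^{-C''K}$, provided that $C$ is large enough.

Put $D=Kk^2$. The differential of the map $Y\mapsto(Z_l)_l\in\dC^D$ is $E\mapsto(V_l'EV_l)_l$. The matrices $EV_l$ can be prescribed freely, at a cost $\sigma^{-1}$ in the Hilbert--Schmidt norm of $E$. Each $V_l'$ contains an identity block. So the Jacobian matrix $Q$ has $D$ singular values at least $\sigma$. As $\Re(Q^*Q)\succeq Q^*Q/2$, the real Jacobian with respect to $\Re Y$ has $D$ singular values at least $\sigma/\sqrt2$. By the Cauchy--Binet formula, one of its $D\times D$ minors has modulus at least $(\sigma/(3n))^D$.

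We now take a union bound over the positions of the $A_l$ and of this minor. There are at most $n^{2kK}(4n^2)^D$ choices. Fix one, and condition on $\Im Y$ and on all real parts except the $D$ selected ones. The $D$ selected real coordinates of $(Z_l)_l$ define a map from $\dR^D$ to $\dR^D$. Its coordinates are ratios of polynomials of degree at most $2n$. By B\'ezout's theorem, each value has at most $(2n)^D$ non-degenerate preimages. By the area formula, the set where all coordinates are at most $ns$ and the Jacobian is at least $(\sigma/(3n))^D$ has volume at most
$$(2n)^D(2ns)^D(3n/\sigma)^D .$$
The conditional density is at most $(C_0\sqrt n)^D$. Multiplying these bounds gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thD}}

Take $R,\kappa$ from Lemma \ref{le:reg}(ii) and fix $T>0$. Put
$$\theta=\kappa/5,\qquad\lambda=\max\Big(1,\frac{2Tv_n}{\theta n}\Big),\qquad k=\lceil8\lambda\rceil=o(n).$$
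Under (S), $\lambda$ is constant. In both cases we may therefore choose $\eps\le\theta$, independent of $n$, such that $C_1\eps\ln(C/(t_0\eps))\le\theta/2$. Let $m_0=\lfloor\eps n\rfloor$ and write $s_j=s_j(Y-z)$.

Fix $z$. By Proposition \ref{prop:inter} and Markov's inequality, with probability at least $1-ne^{-Tv_n}$,
$$\sum_{k<j\le m}\ln(1/s_j)\le\theta n\quad\text{for all }k<m\le m_0 .$$
On this event, $\sum_{k<j\le m_0}\ln_+(1/s_j)\le\theta n$ and $s_{m_0}\ge e^{-2\theta/\eps}$. For $\eta\le1$, the quantity $\frac12\ln(1+\eta^2/s^2)$ is at most $1+\ln_+(1/s)$ and at most $\eta^2/s^2$. So, for all $\eta\le1$ with $\eta^2e^{4\theta/\eps}\le\theta$,
\begin{equation}\label{eq:split}
\ell_{Y,\eta}(z)-\ell_{Y,0}(z)\le3\theta+\frac1n\sum_{j\le k}\ln_+(1/s_j).
\end{equation}
By Fubini's theorem, \eqref{eq:split} holds on $D_R$ outside a set of area $\kappa/2$, with probability at least $1-Cne^{-Tv_n}$. It remains to bound its last term by $2\theta$ outside another set of area $\kappa/2$.

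We use the following observation. Let $\cZ\subset D_R$ be a random set which contains any given $K$ separated points with probability at most $p$. If $\area(\cZ)\ge a\ge2\pi K^2n^{-4}$, then at least half of $\cZ^K$ consists of separated tuples. Hence, by Fubini's theorem,
\begin{equation}\label{eq:fubini}
\dP(\area(\cZ)\ge a)\le2(\pi R^2/a)^Kp .
\end{equation}

Under (S), $k$ is constant. Apply \eqref{eq:fubini} to the $n^2$ sets $\{z\in D_R:|G_{ij}(z)|\ge e^{\theta n/k}\}$, with $a=\kappa/(2n^2)$ and a fixed $K>5kT/\theta$. By Proposition \ref{prop:K}, their union has area at most $\kappa/2$ with probability at least $1-e^{-Tn}$, for $n$ large. Outside the union, $1/s_1\le ne^{\theta n/k}$, which gives the required bound.

Under (S$'$), we may assume that $\|Y\|\le n^{C_0+1}$. For $j\le k=O(n/\ln^5n)$, set
$$\sigma_j=\exp\Big(-\frac{\theta n}{2j\ln n}\Big),\qquad\cZ_j=\{z\in D_R:s_j\le\sigma_j\},\qquad K_j=\Big\lfloor\frac n{j\ln^3n}\Big\rfloor\ge1 .$$
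Then $K_j\ln n=o(\ln(1/\sigma_j))$. Proposition \ref{prop:Kk} and \eqref{eq:fubini}, with $a=\kappa/(2n)$, give
$$\dP\big(\|Y\|\le n^{C_0+1},\ \area(\cZ_j)\ge a\big)\le\sigma_j^{K_jj^2/2}\le e^{-cn^2/\ln^4n}.$$
Outside $\bigcup_j\cZ_j$, the last term of \eqref{eq:split} is at most $\sum_{j\le k}\theta/(2j\ln n)\le\theta$.

In both cases we conclude by Lemma \ref{le:reg}(ii), since $T$ is arbitrary. \qed

\section{Large deviations for L\'evy matrices}\label{sec:levy}

In this section $Y$ is the matrix \eqref{eq:levy}. We first check (S) with any $\beta<\min(\alpha,1)$ and $t_0=1/3$. The first two bounds follow from the bounded density and from $\dE|X|^\beta<\infty$. A disk of radius $t$ misses either $D_t$ or the complement of $D_{3t}$. Thus
\begin{equation}\label{eq:spread}
1-q(t)\ge\min\big(\dP(|Y_{11}|\le t),\ \dP(|Y_{11}|>3t)\big).
\end{equation}
For a large constant $t_1$ and $t_1/a_n\le t\le t_0$, Potter's bounds show that this is at least $c\min(1,t^{-\beta}/n)$. For smaller $t$, we use $1-q(t)\ge1-q(t_1/a_n)\ge c$.

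\subsection{Approximation by a network}

The variables $F(|X_{ij}|)$ are iid and uniform on $[0,1]$. Define $\tilde Y_{ij}=(nF(|X_{ij}|))^{-1/\alpha}$ if $i\ne j$ and this number is at least $1/\ln n$. Define $\tilde Y_{ij}=0$ otherwise. Off the diagonal, the law of $\tilde Y_{ij}$ is $\lambda_\alpha/n$ on $[1/\ln n,\infty)$, plus an atom at $0$. So Theorem \ref{th:BGM} applies to $\tilde Y$. By regular variation, $\tilde Y_{ij}$ is a non-decreasing function of $|Y_{ij}|$ which converges to the identity, locally uniformly on $(0,\infty)$.

\begin{lemma}\label{le:approx}
For every $\delta>0$ and every $\omega\in\dC$ with $|\omega|=1$,
$$\limsup_{\eta\to0}\ \limsup_{\eps\to0}\ \limsup_{M\to\infty}\ \limsup_{n\to\infty}\ \frac1n\ln\dP\Big(d\big(L_{\omega Y},\Phi_{\eta,\eps,M}(U(\tilde Y))\big)>3\delta\Big)=-\infty .$$
\end{lemma}

\begin{proof}
Replacing $X$ by $\omega X$ changes neither $\tilde Y$ nor the validity of (S), so we take $\omega=1$. Let $\hat Y_{ij}=\tilde Y_{ij}Y_{ij}/|Y_{ij}|$. We compare successively
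$$L_Y,\qquad L_{Y,\eta},\qquad L_{\hat Y^{\eps,M},\eta},\qquad L_{\tilde Y^{\eps,M},\eta}=\Phi_{\eta,\eps,M}(U(\tilde Y)).$$
The first comparison is Theorem \ref{thD}.

For the second, by Lemma \ref{le:reg}(i), it suffices to show that $Y-\hat Y^{\eps,M}$ is $\kappa$-negligible, for a given $\kappa$. Let $S$ be the set of indices $u$ such that $|Y_{uu}|>\eps$, or such that $W(u)>M$ for the matrix $\tilde Y$. Consider the sum of the entries larger than $\eps/2$ in a row of $\tilde Y$. These sums are independent over the rows and tight uniformly in $n$. The same holds for the columns. A binomial bound gives, for $n$ large,
$$\dP(|S|\ge\kappa n/2)\le3\cdot2^np^{\kappa n/6},$$
where $p\to0$ as $M\to\infty$ with $\eps$ fixed.

Remove the rows and columns indexed by $S$. The remaining entries with $\tilde Y_{ij}\ge2\eps$ contribute $o(n)$ to the squared Hilbert--Schmidt norm of $Y-\hat Y^{\eps,M}$. For $n$ large, all other remaining entries contribute at most
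$$\Xi=\sum_{i,j}|Y_{ij}|^2\IND_{|Y_{ij}|\le3\eps}.$$
By Karamata's theorem, $\dE\Xi\le C\eps^{2-\alpha}n$ for $n$ large. Since $e^x\le1+2x$ on $[0,1]$, Chernoff's bound gives
$$\dP(\Xi\ge\kappa n/2)\le\exp\Big(-\frac n{9\eps^2}\big(\kappa/2-2C\eps^{2-\alpha}\big)\Big).$$
This proves the second comparison.

For the third, fix $\eta,\eps,M$ and an integer $r$. Call a vertex good if its $r$-neighborhood in the graph of $\tilde Y^{\eps,M}$ is a tree in which each edge has only one non-zero direction. On such a neighborhood, $\hat Y^{\eps,M}$ and $\tilde Y^{\eps,M}$ are conjugate by a diagonal unitary matrix. So, at a good vertex, their $*$-polynomials of degree at most $r$ have the same diagonal entry. By polynomial approximation, it suffices to show that all but $\kappa n$ vertices are good, for any given $\kappa$.

If this fails, then, as the degrees are bounded, there are $cn$ vertex-disjoint cycles of length between $2$ and $2r+1$ formed by entries $\tilde Y_{ij}>\eps$. Here a pair with both directions present counts as a cycle of length $2$. The expected number of such cycles is $O(1)$, and disjoint cycles are independent. The probability is thus at most $C^{n}/\lceil cn\rceil!$, which is superexponentially small.
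\end{proof}

\subsection{Proofs of Theorem \ref{thA} and Proposition \ref{prop:brown}}

Fix $\delta,T>0$. Let $\Phi$ and $\Phi'$ be two of the maps $\Phi_{\eta,\eps,M}$ for which the limit superior in $n$ in Lemma \ref{le:approx}, with $\omega=1$, is less than $-T$. The set $\{\rho:d(\Phi(\rho),\Phi'(\rho))>6\delta\}$ is open, and $U(\tilde Y)$ belongs to it with exponential rate less than $-T$. By the lower bound in Theorem \ref{th:BGM}, this set does not meet $\{\Sigma_\alpha\le T\}$. So the maps $\Phi_{\eta,\eps,M}$ are uniformly Cauchy on the level sets of $\Sigma_\alpha$. This proves Proposition \ref{prop:brown}, with $L_\rho\in\cM$ for the moment.

We may now choose a sequence $\Phi_m$ of these continuous maps with two properties. It converges to $\rho\mapsto L_\rho$ uniformly on the level sets, and the variables $\Phi_m(U(\tilde Y))$ are exponentially good approximations of $L_Y$. By the extended contraction principle \cite[Theorem 4.2.23]{DZ}, $L_Y$ satisfies an LDP in $\cM$ with speed $n$ and rate function \eqref{eq:J}.

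It remains to check \eqref{eq:tight}. Take $0<\theta<\alpha/2$. Then
$$\dE\Big(1+\sum_j|Y_{1j}|^2\Big)^\theta\le1+n\,\dE|Y_{11}|^2\IND_{|Y_{11}|\le1}+n\,\dE|Y_{11}|^{2\theta}\IND_{|Y_{11}|>1}\le C .$$
By Lemma \ref{le:reg}(iii) and the independence of the rows, the probability in \eqref{eq:tight} is at most $(Ce^{-\theta b})^n$. So the LDP holds in $\cP(\dC)$. Since $J_\alpha(L_\rho)\le\Sigma_\alpha(\rho)$, each $L_\rho$ is a probability measure.

The infimum in \eqref{eq:J} is attained when finite, because $\rho\mapsto L_\rho$ is continuous on each compact level set. As $\Sigma_\alpha$ has a unique zero, so does $J_\alpha$. Finally, $\Sigma_\alpha$ and the maps $\Phi_{\eta,\eps,M}$ depend only on $\alpha$. \qed

\subsection{Proof of Theorem \ref{thB}}

By Lemma \ref{le:approx}, $L_Y$ and its rotation $L_{\omega Y}$ are exponentially equivalent. The lower bound of the LDP then shows that $J_\alpha(\mu)=\infty$ unless $\mu$ is rotation invariant.

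Conversely, let $\mu$ be a finite mixture, with weights $p_h$, of uniform laws on centered circles of radii $r_h>0$. Such measures are dense among rotation invariant probability measures. By the upper bound of the LDP, it suffices to prove that, for every $\delta>0$,
$$\dP(d(L_Y,\mu)\le4\delta)\ge e^{-O(n)}.$$

Split $\{1,\dots,n\}$ into blocks of sizes $p_hn+O(1)$, and let $0<\eps<\min_hr_h$. Let $\pi$ be a permutation which acts on each block as a single cycle. Let $E_\pi$ be the event that $r_h\le|Y_{i\pi(i)}|\le r_h+\eps$ for every $h$ and every $i$ in block $h$, and that all other entries have modulus at most $\eps$. These events are disjoint. There are $n!\,e^{-O(n)}$ of them, and each has probability at least $n^{-n}e^{-O(n)}$. It is thus enough to show that, for some $\eps$ and all large $n$,
\begin{equation}\label{eq:cond}
\dP\big(d(L_Y,\mu)\le4\delta\mid E_\pi\big)\ge1/4 .
\end{equation}

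We work conditionally on $E_\pi$, so that the entries are still independent. For small $\eps$ and $n\ge n(\eps)$, they satisfy (S) with $t_0=\eps/10$ and with $\beta,C_0$ independent of $\eps$. For the entries off the cycles, this follows as in \eqref{eq:spread}, because
$$\dP(3t<|Y_{11}|\le\eps)\ge c\,\dP(|Y_{11}|>3t)\quad\text{for }t\le t_0 .$$
For an entry on a cycle, the conditioning event has probability of order $1/n$. Its modulus converges to a nearly uniform law on an interval of length $\eps$, so no disk of radius $t_0$ has probability more than $1/2$.

Let $N$ have entries $N_{i\pi(i)}=r_hY_{i\pi(i)}/|Y_{i\pi(i)}|$ for $i$ in block $h$, and zeros elsewhere. This matrix is normal. Its eigenvalues in block $h$ are equally spaced on the circle of radius $r_h$, so $L_N\to\mu$. Moreover, $L_{N,\eta}$ is the convolution of $L_N$ with the density $\eta^2/(\pi(|z|^2+\eta^2)^2)$. By Markov's inequality, with probability at least $1/2$,
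\begin{equation}\label{eq:YN}
\|Y-N\|_\HS^2\le C\eps^{2-\alpha}n .
\end{equation}

Take $R,\kappa$ from Lemma \ref{le:reg}(ii). Choose $b>0$ such that the points within distance $b$ of the circles have area at most $\kappa/2$. Then fix $\eta\le1$ such that $2\eta^2/b^2\le\kappa/3$ and $d(L_{N,\eta},L_N)\le\delta$.

Let $z$ be at distance more than $b$ from the circles. On the event \eqref{eq:YN}, Mirsky's inequality shows that $Y-z$ has at most $m=\lceil4C\eps^{2-\alpha}n/b^2\rceil$ singular values below $b/2$. Therefore
$$\ell_{Y,\eta}(z)-\ell_{Y,0}(z)\le\frac\kappa3+\frac mn+\frac1n\sum_{j\le m}\ln_+\frac1{s_j(Y-z)} .$$
Both $m/n$ and $(m/n)\ln(n/(t_0m))$ are small when $\eps$ is small. Apply Proposition \ref{prop:inter} with $\lambda=1$, with a union bound over the indices up to $m$. For the eight smallest singular values, use that $\dP(s_1(Y-z)\le e^{-\sqrt n})\to0$, by \eqref{eq:ball}. For $\eps$ small, the right side above is then at most $\kappa$ with probability tending to $1$, uniformly in $z$.

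By Fubini's theorem and Lemma \ref{le:reg}(ii), $d(L_Y,L_{Y,\eta})\le\delta$ on the event \eqref{eq:YN}, up to a set of probability $o(1)$. Decreasing $\eps$ if needed, Lemma \ref{le:reg}(i) gives $d(L_{Y,\eta},L_{N,\eta})\le\delta$ on the same event. This proves \eqref{eq:cond}. \qed

\section{Large deviations for stretched exponential tails}\label{sec:stretched}

In this section $Y$ is the matrix \eqref{eq:stretched} and $v_n=n^{1+\alpha/2}$. The assumptions give $\dP(|X|\ge t)\le e^{-2c_0t^\alpha}$ for some $c_0>0$ and all large $t$. Hence (S$'$) holds, and Theorem \ref{thD} applies at speed $v_n$. We decompose the entries according to their size, following Bordenave and Caputo \cite{BC}.

\subsection{The bulk of the entries}

For a square matrix $A$, let $\nu_{A,z}$ be the symmetrized distribution of the singular values of $A-z$. Let $\nu_{\rm sc}$ be the semicircle law on $[-2,2]$, and let $\boxplus$ denote free convolution. Set
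$$\ell^\boxplus_{A,\eta}(z)=\frac12\int\ln(x^2+\eta^2)\,d(\nu_{A,z}\boxplus\nu_{\rm sc})(x),\qquad L_A^\boxplus=\frac1{2\pi}\Delta\ell^\boxplus_{A,0}.$$
The measure $L_0^\boxplus$ is the circular law. We use two known facts.

First, any measure $\nu\boxplus\nu_{\rm sc}$ has a density bounded by $1/\pi$ \cite{Bia}. Consequently,
\begin{equation}\label{eq:biane}
0\le\ell^\boxplus_{A,\eta}-\ell^\boxplus_{A,0}\le\eta .
\end{equation}
Second, if $A_n\in M_n(\dC)$ are deterministic and $\nu_{A_n,z}\to\nu$ weakly, then $\nu_{A_n+Y,z}\to\nu\boxplus\nu_{\rm sc}$ almost surely \cite{DS}. Passing to subsequences, we deduce that for fixed $z$ and $\eta>0$,
\begin{equation}\label{eq:DS}
\ell_{A_n+Y,\eta}(z)-\ell^\boxplus_{A_n,\eta}(z)\to0\quad\text{in probability, whenever }\|A_n\|_\HS^2=O(n).
\end{equation}
The second moment bound makes the logarithm uniformly integrable here.

Put $b_n=(\ln n)^{2/\alpha}$ and $Y^0_{ij}=Y_{ij}\IND_{|X_{ij}|\le b_n}$. For a finite set $S\subset\dC$ and $N>0$, let $\mathcal A_n(S,N)$ be the set of $n\times n$ matrices with at most $Nn$ non-zero entries, all in $S$. It has $e^{O(n\ln n)}$ elements.

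\begin{lemma}\label{le:bulk}
Let $\delta>0$. For all small enough $\eta>0$ and all $S,N$, with probability at least $1-e^{-cn^2/b_n^2}$ for $n$ large,
$$d\big(L_{A+Y^0,\eta},L_A^\boxplus\big)\le\delta\quad\text{for all }A\in\mathcal A_n(S,N).$$
\end{lemma}

\begin{proof}
As $\dE\|Y-Y^0\|^2_\HS=o(n)$, the convergence \eqref{eq:DS} also holds with $Y^0$ in place of $Y$. The function $\ln(x^2+\eta^2)$ is a difference of two convex Lipschitz functions. Using \eqref{eq:herm} as in \cite{GZ}, we see that $\ell_{A+Y^0,\eta}(z)$ is a difference of two convex $O(1/n)$-Lipschitz functions of the variables $\sqrt n\,Y^0_{ij}$. These variables are independent and bounded by $b_n$. Talagrand's inequality \cite{Tal} and \eqref{eq:DS} give, for each $t>0$ and $n$ large, uniformly in $A\in\mathcal A_n(S,N)$,
$$\dP\big(|\ell_{A+Y^0,\eta}(z)-\ell^\boxplus_{A,\eta}(z)|>t\big)\le e^{-cn^2/b_n^2}.$$
The first function is $\eta^{-1}$-Lipschitz in $z$. So is the second, by \eqref{eq:DS} applied to direct sums of copies of $A$. We take a union bound over $A$ and over a finite net of points $z$, and conclude with \eqref{eq:biane}.
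\end{proof}

\subsection{Proof of Theorem \ref{thC}}

We start with two estimates. For fixed $\eps,b>0$,
\begin{align}
\limsup_n\frac1{v_n}\ln\dP\Big(\sum_{i,j}|Y_{ij}|^\alpha\IND_{|Y_{ij}|>\eps}\ge bn\Big)&\le-c_0b,\label{eq:large}\\
\limsup_n\frac1{v_n}\ln\dP\Big(\sum_{i,j}|Y_{ij}|^2\IND_{b_n<|X_{ij}|\le\eps\sqrt n}\ge bn\Big)&\le-c_0b\,\eps^{\alpha-2}.\label{eq:medium}
\end{align}
Both follow from Chernoff's bound, since $\dE\, e^{c_0|X|^\alpha}\IND_{|X|>b_n}\le n^{-2}$ for $n$ large. For \eqref{eq:medium}, we also use that $|x|^2\le(\eps\sqrt n)^{2-\alpha}|x|^\alpha$ when $|x|\le\eps\sqrt n$.

By Hoeffding's inequality, $\|Y^0\|_\HS^2\le2n$ with probability at least $1-e^{-cn^2/b_n^4}$. Moreover,
$$\ln\Big(1+\sum_j|Y_{ij}|^2\Big)\le\sum_j|Y_{ij}|^2\IND_{|Y_{ij}|\le1}+C\sum_j|Y_{ij}|^\alpha\IND_{|Y_{ij}|>1}.$$
Together with Lemma \ref{le:reg}(iii), these bounds give \eqref{eq:tight}. By compactness of $\cM$ and \cite[Theorem 4.1.11]{DZ}, it remains to estimate the probabilities of small balls.

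Fix $\delta,T>0$. We say that an event is \emph{negligible} if its probability is at most $e^{-Tv_n(1+o(1))}$. Choose $\eta$ so small that Lemma \ref{le:bulk} applies and $\{d(L_Y,L_{Y,\eta})>\delta\}$ is negligible. Take $\kappa$ from Lemma \ref{le:reg}(i). Choose $\eps$ so small that the event in \eqref{eq:medium}, with $b=\kappa/4$, is negligible. For given $S$ and $N$, outside a negligible event, we then have
\begin{equation}\label{eq:key}
d(L_Y,L_A^\boxplus)\le3\delta\quad\text{for every }A\in\mathcal A_n(S,N)\text{ such that }Y-Y^0-A\text{ is $\kappa$-negligible.}
\end{equation}

\paragraph{Upper bound}
By \eqref{eq:large}, there are $N$ and $M$ such that, outside a negligible event, at most $Nn$ entries of $Y$ exceed $\eps$ in modulus and at most $\kappa n/2$ exceed $M$. Partition $\{\eps<|x|\le M\}$ into finitely many cells of diameter at most $\sqrt{\kappa/(4N)}$.

Consider first the cells on whose closure $I$ is identically infinite. A given entry falls in one of them with probability $e^{-t_nn^{\alpha/2}}$, where $t_n\to\infty$. So the event that $\kappa n/2$ entries do so is negligible. In the closure of every other cell, choose a point minimizing $I$, and let $S$ be the set of these points. Define $A$ by replacing each entry of $Y$ in such a cell by the chosen point, and all other entries by $0$.

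Outside a negligible event, $A\in\mathcal A_n(S,N)$ and $Y-Y^0-A$ is $\kappa$-negligible. By the LDP upper bound for $X$, uniformly in $B\in\mathcal A_n(S,N)$,
$$\dP(A=B)\le e^{-v_n(\cI(B)-o(1))}.$$
There are only $e^{o(v_n)}$ such matrices $B$. From \eqref{eq:key}, for every $\mu\in\cM$,
$$\limsup_n\frac1{v_n}\ln\dP\big(d(L_Y,\mu)\le\delta\big)\le-\min\Big(T,\ \inf\{\cI(B):d(L_B^\boxplus,\mu)\le4\delta\}\Big),$$
where $B$ runs over square matrices of all sizes. We let $T\to\infty$ and then $\delta\to0$.

\paragraph{Lower bound}
Let $B\in M_m(\dC)$ with $\cI(B)<\infty$, and take $T>\cI(B)$ above. Let $A\in M_n(\dC)$ be the direct sum of $\lfloor n/m\rfloor$ copies of $B$, completed by zeros. Then $L_A^\boxplus\to L_B^\boxplus$. For a small $t>0$, let $E$ be the event that $|Y_{ij}-A_{ij}|<t$ whenever $A_{ij}\ne0$, and that $|Y_{ij}|\le\eps$ otherwise. By the LDP lower bound for $X$,
$$\dP(E)\ge e^{-v_n(\cI(B)+o(1))}.$$
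If $t$ is small enough, $Y-Y^0-A$ is $\kappa$-negligible on $E$, outside a negligible event. By \eqref{eq:key},
$$\liminf_n\frac1{v_n}\ln\dP\big(d(L_Y,L_B^\boxplus)\le4\delta\big)\ge-\cI(B).$$
The two bounds give the LDP with rate function $J_I$.

\paragraph{The minimizer}
We have $J_I(L_0^\boxplus)=0$, since $I(0)=0$. Conversely, if $J_I(\mu)=0$, there are matrices $B$ with $L_B^\boxplus\to\mu$ and $\cI(B)\to0$. As $I(x)\ge c|x|^\alpha$, for each $\kappa>0$ these matrices are eventually $\kappa$-negligible: we separate the entries of modulus larger than $1$ from the others. Apply Lemmas \ref{le:reg}(i) and \ref{le:bulk} to direct sums of copies of $B$ and to the zero matrix. This gives $d(L_B^\boxplus,L_0^\boxplus)\to0$, so $\mu$ is the circular law. \qed

\end{document}
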